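\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\providecommand{\abs}[1]{\left\lvert#1\right\rvert}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{ques*}{Question}
\newtheorem{exmp}{Example}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\J{\mathcal{J}}

\begin{document}
\title{A uniform count of periodic points for morphisms of $\P^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a morphism $f:\P^N\to\P^N$ of degree $d\ge2$ over $\C$, the equation $f^n(P)=P$ has about $d^{Nn}$ solutions counted with multiplicity. We prove that, for $n\ge n_0$, the multiple solutions contribute at most $d^{(N-c)n}$, where $c>0$ and $n_0$ depend only on $N$. This gives an asymptotic formula for the number of periodic cycles whose error term is uniform over all maps of all degrees. It also determines, uniformly and asymptotically, the least degree of a hypersurface containing the points of minimal period $n$.
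\end{abstract}

\maketitle

Let $f:\P^N\to\P^N$ be a morphism of algebraic degree $d\ge2$ over $\C$, and write $f^n$ for its $n$-fold composition. The fixed points of $f^n$ form a finite scheme $\Fix(f^n)$. If $a_P(n)$ denotes its multiplicity at $P$, then \cite{FS}
\begin{equation}\label{eq_total}
  \sum_P a_P(n)=1+d^n+\cdots+d^{Nn}.
\end{equation}
A point of $\Fix(f^n)$ is \emph{simple} if $a_P(n)=1$, that is, if $1$ is not an eigenvalue of $Df^n(P)$. It has \emph{minimal period} $n$ if no earlier iterate fixes it. The total (\ref{eq_total}) is the same for every $f$, but the number of actual points is not.

In dimension one the difference is small for every map. By Fatou's theorem each cycle of parabolic basins contains a critical point \cite[\S10]{Milnor}, and so
\begin{equation}\label{eq_fatou}
  \sum_{P\in\Fix(f^n)}(a_P(n)-1)\le(2d-2)n.
\end{equation}
Baker \cite{Baker} showed that every minimal period $n\ge4$ occurs. For $N\ge2$ the critical locus is infinite, and the left side of (\ref{eq_fatou}) can grow exponentially. This leaves the following problem.

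\begin{ques*}
Is the number of points of minimal period $n$ asymptotic to $d^{Nn}$ as $n\to\infty$, uniformly in $f$?
\end{ques*}

The known results for $N\ge2$ treat one map at a time. Forn\ae ss and Sibony \cite{FS} proved that there are infinitely many periodic points. Briend and Duval \cite{BD} proved that the repelling periodic points equidistribute, which gives the asymptotic formula for each fixed $f$. De Th\'elin, Dinh and Kaufmann \cite{DDK} obtained an exponential rate in that theorem. Hutz \cite{Hutz} studied the multiplicities $a_P(n)$ algebraically and deduced that all large prime periods occur. The constants in these results depend on $f$. Since the moduli space of maps is not compact, they do not answer the question, which to our knowledge has been open even for quadratic maps of $\P^2$.

In this article we give an affirmative answer, with a power saving and with constants that are also independent of the degree.

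\begin{thm}\label{thm_count}
For each $N\ge1$ there are $c>0$ and $n_0$ with the following property. For every morphism $f:\P^N\to\P^N$ over $\C$ of degree $d\ge2$ and every $n\ge n_0$,
\begin{equation*}
  \sum_{a_P(n)\ge2}a_P(n)\le d^{(N-c)n},
\end{equation*}
and the number of simple points of minimal period $n$ differs from $d^{Nn}$ by at most $d^{(N-c)n}$.
\end{thm}

We deduce this from the case $\lambda=1$ of a statement about multipliers.

\begin{thm}\label{thm_eigenvalue}
For each $N\ge1$ there are $c>0$ and $n_0$ such that, for every $f$ as above, every $n\ge n_0$ and every $\lambda\in\C$ with $\abs{\lambda}\le1$, the subscheme of $\Fix(f^n)$ defined by $\det(\lambda-Df^n)=0$ has length at most $d^{(N-c)n}$.
\end{thm}

Section \ref{sect_problem} explains the method and fixes notation. Section \ref{sect_structures} describes the algebraic relations satisfied by the derivatives of iterates. Section \ref{sect_proof} proves the two theorems. Section \ref{sect_examples} gives consequences, examples, and the questions that remain.

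\section{Discussion of the problem}\label{sect_problem}

The fixed point equations have degree about $d^n$, and $\det(\lambda-Df^n)$ has degree at least as large, so B\'ezout's theorem gives nothing directly. We will find a hypersurface of degree at most $d^{(1-c)n}$ containing their common zeros. The steps are as follows.
\begin{enumerate}
  \item Write $f^n=g\circ h$, where $g$ is a short iterate. At the points in question,
  \begin{equation*}
    y=h(x),\qquad x=g(y),\qquad \det(\lambda-Dg(y)Dh(x))=0.
  \end{equation*}
  \item Use the last two equations and a dimension count to obtain a relation among $x$, $y$ and $Dh(x)$ whose degree is much smaller than $\deg g$.
  \item Show that this relation does not hold identically when $y=h(x)$.
\end{enumerate}
Step (2) is the auxiliary polynomial method of Thue, Siegel and Stepanov. Related uses are Osgood's work on moving targets \cite{Osgood} and the gcd bounds of Corvaja and Zannier \cite{CZ}.

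The main difficulty is step (3), because relations of low degree do hold for power maps, Latt\`es maps and skew products. We show that such relations are always accounted for by an invariant geometric structure, and we carry out step (2) modulo that structure. These structures are first order relatives of Malgrange's groupoid, see \cite{Casale}. The idea of extracting them from a stabilizer comes from zero estimates on algebraic groups \cite{Philippon}. The only analytic input is the following qualitative fact.

\begin{prop}[\cite{BD,FS}]\label{prop_repelling}
The periodic points at which all eigenvalues of the multiplier matrix have modulus greater than $1$ are Zariski dense in $\P^N$.
\end{prop}

Indeed, they equidistribute to a measure that gives no mass to proper subvarieties.

Throughout, $C,C_1,C_2,\ldots$ are positive integers depending only on $N$, and $C$ may change from line to line. \emph{General} means outside a proper Zariski closed set, and \emph{very general} means outside a countable union of such sets.

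\begin{defn}
A constructible subset of $\C^M$ has \emph{complexity at most $D$}, where $D\ge2$, if it is a Boolean combination of at most $D$ polynomial equations of degree at most $D$. There is no condition on the coefficients.
\end{defn}

\begin{lem}\label{lem_complexity}
Suppose that the number of variables is bounded in terms of $N$.
\begin{enumerate}
  \item A set defined from sets of complexity at most $D$ by a first order formula, of length bounded in terms of $N$, has complexity at most $D^C$. So do its closure and the irreducible components of its closure.
  \item A set of complexity at most $D$ which is not dense lies in a hypersurface of degree at most $D^2$.
  \item Let $V$ be an irreducible variety of complexity at most $D$, with coordinates $(v,w)$ such that $v$ is a transcendence basis of $\C(V)$. There are a polynomial function $\alpha$ on $V$ and polynomials $e(v)\neq0$, $p(v,T)$, $\tilde w_i(v,T)$ of degree at most $D^C$, with $p$ irreducible and monic in $T$, such that on $V$
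  \begin{equation*}
    p(v,\alpha)=0,\qquad e(v)w_i=\tilde w_i(v,\alpha).
  \end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is effective quantifier elimination together with the B\'ezout inequality \cite{Heintz}. For (2), multiply the nonzero polynomials in a description of the set.

For (3), let $\Pi(v,\ell,T)$ be the irreducible relation among $v$, an indeterminate vector $\ell$, and $T=\ell\cdot w$. It has degree at most $D^C$ by (1). Differentiation gives $w_i\,\partial_T\Pi=-\partial_{\ell_i}\Pi$. Specialize $\ell$ to a general vector, and invert $\partial_T\Pi$ modulo $\Pi$ using their resultant in $T$. Take $\alpha$ to be $\ell\cdot w$ times the leading coefficient of $\Pi$ in $T$.
\end{proof}

\section{Invariant structures}\label{sect_structures}

Fix an affine chart $X=\C^N\subset\P^N$. We regard $f^k$ as a rational map of $X$, with Jacobian matrix $Df^k$. Define the spaces of frames and of jets by
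\begin{equation*}
  \F=X\times\GL_N,\qquad \J=X\times X\times\GL_N,
\end{equation*}
and define rational maps $\hat f:\F\dashrightarrow\F$ and $\sigma_k:X\dashrightarrow\J$ by
\begin{equation*}
  \hat f(x,\xi)=(f(x),Df(x)\xi),\qquad \sigma_k(x)=(x,f^k(x),Df^k(x)).
\end{equation*}
The map $\hat f$ commutes with the right action of $\GL_N$ on $\F$. A subscript $x$ denotes the fiber over $x$ in the first factor. We say that a subset of $\J$ \emph{contains $\sigma_k$} if it contains $\sigma_k(x)$ for general $x$.

\begin{defn}
An \emph{invariant structure} $(\Sigma,G,\gamma)$ consists of an irreducible closed set $\Sigma\subset\F$, an algebraic subgroup $G\subset\GL_N$, and a matrix $\gamma$ normalizing $G$, such that
\begin{enumerate}
  \item for general $x$, the fiber $\Sigma_x$ is a single coset $\xi_xG$;
  \item $\hat f(\Sigma)$ is dense in $\Sigma\gamma$.
\end{enumerate}
Its \emph{complexity} is that of $\Sigma$.
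\end{defn}

\begin{exmp}
Every map has the trivial structure $(\F,\GL_N,1)$. The power map $(x_1^d,\ldots,x_N^d)$ also has the structure with $G=\{1\}$, $\xi_x=\operatorname{diag}(x_1,\ldots,x_N)$, and $\gamma$ the scalar $d$.
\end{exmp}

Given an invariant structure, let $V_k\subset\J$ be the closure of
\begin{equation*}
  \{(x,y,\xi'\gamma^k\xi^{-1}) : (x,\xi),(y,\xi')\in\Sigma\}.
\end{equation*}
It is irreducible of dimension $2N+\dim G$, and its fiber over a general $(x,y)$ is
\begin{equation}\label{eq_fiber}
  V_k(x,y)=\xi_y\gamma^kG\xi_x^{-1}.
\end{equation}
Since $\hat f^k(\Sigma)$ is dense in $\Sigma\gamma^k$, the set $V_k$ contains $\sigma_k$. If the structure has complexity at most $D$, then $V_k$ has complexity at most $D^C$ \emph{for all $k$}, because $\gamma^k$ is a constant matrix.

\subsection{Eigenvalues}

The relations defining the $V_k$ never force an eigenvalue in the closed unit disc.

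\begin{prop}\label{prop_transverse}
Let $(\Sigma,G,\gamma)$ be an invariant structure, $n\ge1$, and $\abs{\lambda}\le1$. The function $u\mapsto\det(\lambda-u)$ does not vanish identically on any component of $\gamma^nG$.
\end{prop}

\begin{proof}
By Proposition \ref{prop_repelling} there is a repelling point $x\in X$, of some period $k$, for which $\Sigma_x$ is a single coset $\xi G$. The map $\hat f^k$ is regular at $(x,\xi)$, so $\xi^{-1}Df^k(x)\xi\in G\gamma^k$. Thus
\begin{equation}\label{eq_expanding}
  \gamma^kG\text{ contains a matrix whose eigenvalues all have modulus greater than }1.
\end{equation}

Let $\Gamma$ be the Zariski closure of the group generated by $G$ and $\gamma$. Then $G$ is normal in $\Gamma$ and $\Gamma/G$ is commutative. Suppose that $\lambda$ is an eigenvalue of every element of a component $uG^\circ$ of $\gamma^nG$. In particular $\lambda\ne0$. As $uG^\circ$ is irreducible, the same holds on one composition factor $E$ of the $\Gamma$-module $\C^N$. Replace all groups and matrices by their images in $\GL(E)$. Now $\Gamma$ acts irreducibly, so it is reductive.

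Use a bar for images in $\PGL(E)$. The $\Gamma$-module $\Lie\overline\Gamma/\Lie\overline G$ has trivial action, and it is a subquotient of $\mathfrak{sl}(E)$. By Schur's lemma and complete reducibility it is zero. Hence $\overline{uG^\circ}$ is a component of $\overline\Gamma$. Every component of a complex linear algebraic group contains an element of finite order, so we may choose $u$ so that some power of it is scalar. All eigenvalues of $u$ then have modulus $\abs{\lambda}$.

Suppose that $\det$ is nonconstant on $G^\circ$. Then the trace is a nonzero $\Gamma$-invariant linear form on $\Lie G$. By complete reducibility $\Lie G$ has a nonzero invariant element, which is a scalar. So $2u\in uG^\circ$, although $2u$ does not have the eigenvalue $\lambda$. Therefore $\det$ is constant on $G^\circ$, and $\abs{\det}=1$ on $G$. It follows that
\begin{equation*}
  \abs{\det\gamma}^n=\abs{\det u}=\abs{\lambda}^{\dim E}\le1,
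\end{equation*}
whereas (\ref{eq_expanding}) gives $\abs{\det\gamma}>1$.
\end{proof}

\subsection{A zero estimate}

We next show that relations of low degree produce invariant structures.

\begin{prop}\label{prop_zero}
There is a constant $C_1$ with the following property. Let $D\ge d$ and $D^{C_1}\le d^n$. If a closed set $V_*\subset\J$ of complexity at most $D$ contains $\sigma_n$, then there is an invariant structure $(\Sigma,G,\gamma)$ of complexity at most $D^{C_1}$ with
\begin{equation*}
  2N+\dim G\le\dim V_*.
\end{equation*}
\end{prop}

\begin{proof}
\emph{Step 1: a minimal variety.}
Let $\kappa$ be a constant depending only on $N$, to be fixed in Step 2. Start with a component of $V_*$ containing $\sigma_n$, of complexity at most $D_1$, where $D_1\ge D$. If a constructible set of smaller dimension and complexity at most $D_1^\kappa$ contains $\sigma_n$, pass to a component of its closure containing $\sigma_n$ and increase $D_1$ accordingly. After at most $\dim\J$ steps we have an irreducible closed $V\subset\J$ containing $\sigma_n$, of complexity at most $D_1$, such that $\dim V\le\dim V_*$, $D\le D_1\le D^C$, and
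\begin{equation}\label{eq_minimal}
  \text{every set of complexity at most $D_1^\kappa$ containing $\sigma_n$ has dimension at least $\dim V$.}
\end{equation}

For $\eta=(x,\xi)\in\F$ put
\begin{equation*}
  W(\eta)=V_x\xi=\{(y,A\xi):(x,y,A)\in V\}\subset\F.
\end{equation*}
Then $W(\eta u)=W(\eta)u$ for $u\in\GL_N$. Let $U\subset X$ be the open set on which $f,\ldots,f^{N^2+1}$ take values in $X$ and have invertible derivative. For $0\le k\le N^2+1$ define an equivalence relation on $U\times\GL_N$ by
\begin{equation*}
  \eta\sim_k\eta'\quad\Longleftrightarrow\quad W(\hat f^i\eta)=W(\hat f^i\eta')\ \text{ for }0\le i\le k.
\end{equation*}
It is invariant under $\GL_N$. By Lemma \ref{lem_complexity}, its classes and their projections to $X$ have complexity at most $D_1^{C'}$, where $C'$ depends on $N$ but not on $\kappa$.

\emph{Step 2: $W$ is constant on the fibers of an iterate.}
Let $L$ be the least integer with $d^L>D_1^{2C'}$. Then $d^L\le D_1^{2C'+1}$. Let $V'$ be the set of $(x,y,A)\in V$ such that
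\begin{equation*}
  \bigl(x',\,y,\,A\,Df^L(x)^{-1}Df^L(x')\bigr)\in V
\end{equation*}
whenever $x'\in X$, $f^L(x')=f^L(x)\in X$, and both derivatives are invertible. The complexity of $V'$ is bounded by a power of $D_1$ whose exponent does not depend on $\kappa$. We take $\kappa$ to be that exponent, and then take $C_1$ so large that $L\le n$.

By the chain rule for $f^n=f^{n-L}\circ f^L$, the set $V'$ contains $\sigma_n$. By (\ref{eq_minimal}) it is dense in $V$. For general $x$ the fiber $V'_x$ is thus dense in $V_x$. It is also closed, so $V'_x=V_x$. Applying this to both $x$ and $x'$ gives
\begin{equation*}
  V_x\,Df^L(x)^{-1}=V_{x'}\,Df^L(x')^{-1}
\end{equation*}
for $x,x'$ in a general fiber of $f^L$. In other words, $W$ is constant on general fibers of $\hat f^L$.

The map $\hat f^i$ sends fibers of $\hat f^L$ into fibers of $\hat f^L$. So the $\sim_k$-class of a very general point contains a whole fiber of $\hat f^L$, and its projection to $X$ contains a general fiber of $f^L$. Such a fiber is a reduced complete intersection of $N$ forms of degree $d^L$, and therefore lies on no hypersurface of smaller degree. By Lemma \ref{lem_complexity}(2) and the choice of $L$,
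\begin{equation}\label{eq_dense}
  \text{the $\sim_k$-class of a very general point has dense image in $X$.}
\end{equation}

\emph{Step 3: the structure.}
Fix a very general $\eta_0\in\F$, let $Y_k$ be its $\sim_k$-class, and let $G_k\subset\GL_N$ be the common stabilizer of $W(\hat f^i\eta_0)$ for $0\le i\le k$. Each nonempty fiber of $Y_k$ over $X$ is a coset of $G_k$. The groups $G_k$ decrease, so $\dim G_k=\dim G_{k+1}$ for some $k\le N^2$. Fix this $k$.

By (\ref{eq_dense}), some component $\Sigma$ of $\overline{Y_{k+1}}$ dominates $X$. Its dimension is $N+\dim G_k$, so it is also a component of $\overline{Y_k}$. The components of $\overline{Y_k}$ dominating $X$ are the translates $\Sigma u$ with $u\in G_k$. Their general fibers are unions of $G_k^\circ$-cosets, so distinct translates are disjoint over a general $x$. Hence, if $G$ is the stabilizer of $\Sigma$, the general fiber of $\Sigma$ is a single $G$-coset.

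Let $Y'$ be the $\sim_k$-class of $\hat f\eta_0$. By (\ref{eq_dense}), the images of $Y'$ and $Y_k$ in $X$ meet. Since $\sim_k$ is invariant under $\GL_N$, the class $Y'$ is a right translate of $Y_k$. By definition, $\hat f$ maps the general point of $\Sigma\subset\overline{Y_{k+1}}$ into $Y'$. The image $\hat f(\Sigma)$ dominates $X$ and has the same dimension as $\Sigma$. It is therefore dense in $\Sigma\gamma$ for some $\gamma\in\GL_N$. As $G$ stabilizes $\hat f(\Sigma)$, we have $\gamma G\gamma^{-1}\subset G$. Equality holds because the two groups have the same dimension and the same number of components. Thus $(\Sigma,G,\gamma)$ is an invariant structure, and its complexity is at most $D_1^C\le D^{C_1}$ for large $C_1$.

Finally, $V$ contains $\sigma_n$, so a general $\eta\in\Sigma$ satisfies $\hat f^n\eta\in W(\eta)=W(\eta_0)$. Hence $\Sigma\gamma^n\subset W(\eta_0)$, and $N+\dim G\le\dim W(\eta_0)=\dim V-N$.
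\end{proof}

\section{The uniform bound}\label{sect_proof}

Fix $f$, $\lambda$ and $n\ge n_0$, where $n_0$ is large in terms of $N$. Choose the chart $X$ to contain $\Fix(f^n)$. Let $\O$ be the coordinate ring of this finite scheme, and put
\begin{equation*}
  \tau=\det(\lambda-Df^n)\in\O.
\end{equation*}

\begin{lem}\label{lem_bezout}
For every nonzero polynomial $R$ on $X$ we have $\dim_\C\O/(R)\le(\deg R)(d^n+1)^{N-1}$.
\end{lem}

\begin{proof}
Write $f^n=(F_1/F_0,\ldots,F_N/F_0)$, where the $F_i$ have degree at most $d^n$ and no common zero. Then $\Fix(f^n)$ is defined by the polynomials $F_i-x_iF_0$. As it is finite, $N-1$ general linear combinations of them have only finitely many common zeros on $R=0$. Apply B\'ezout's theorem.
\end{proof}

\subsection{Choosing the structure}

We use constants $C_2$ and $C_3$. The first will be determined by Lemma \ref{lem_complexity} alone. The second is sufficiently large in terms of $N$, $C_1$ and $C_2$; in particular $C_3\ge(C_2+1)C_1$. Put $K=(C_3+1)C_1$.

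Let $r(D)$ be the least value of $\dim G$ among invariant structures of complexity at most $D$. Because of the trivial structure, this is defined once $D$ is large in terms of $N$. It is nonincreasing and lies between $0$ and $N^2$. Put
\begin{equation*}
  j_0=\left\lfloor \frac{n}{2K^{N^2+1}}\right\rfloor .
\end{equation*}
Among the numbers $d^{j_0K^i}$ with $0\le i\le N^2$ there is one, which we call $D$, such that $r(D)=r(D^K)$. Call this common value $r$. We have
\begin{equation}\label{eq_scale}
  d^{j_0}\le D,\qquad D^K\le d^{n/2}.
\end{equation}
Fix an invariant structure of complexity at most $D$ with $\dim G=r$. For $C_2$ large, the associated varieties $V_k$ have complexity at most $\Delta=D^{C_2}$.

Define $j$ by $d^j=D^{C_3}$, and set
\begin{equation*}
  g=f^j,\qquad h=f^{n-j},\qquad b=d^j,\qquad a=d^{n-j}.
\end{equation*}
By (\ref{eq_scale}), $b\le D^K\le a$. Write the points of $V_{n-j}$ as $(x,y,A)$, and those of $V_j$ as $(y,x,B)$. Choose $r$ entries $t=(t_1,\ldots,t_r)$ of $A$ such that $(x,y,t)$ is a transcendence basis of $\C(V_{n-j})$. Choose $r$ entries $s$ of $B$ in the same way. Let $t(x)$ and $s(y)$ be the corresponding entries of $Dh(x)$ and $Dg(y)$.

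\begin{lem}\label{lem_independent}
Let $Q$ be a nonzero polynomial in $2N+r$ variables.
\begin{enumerate}
  \item If $\deg Q\le\Delta$, then $Q(g(y),y,s(y))\ne0$ in $\C(y)$.
  \item If $\deg Q\le b$, then $Q(x,h(x),t(x))\ne0$ in $\C(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, then $V_j\cap\{Q=0\}$ contains $\sigma_j$. It has complexity at most $2\Delta$ and dimension less than $2N+r$. Since $(2\Delta)^{C_1}\le b\le D^K$, Proposition \ref{prop_zero} gives an invariant structure of complexity at most $D^K$ whose group has dimension less than $r$. This contradicts $r(D^K)=r$. Part (2) follows in the same way from $(2b)^{C_1}\le D^K\le a$.
\end{proof}

From now on we also regard $x$, $y=h(x)$, $A=Dh(x)$ and $B=Dg(y)$ as having entries in $\O$. In $\O$ they satisfy all polynomial equations that hold on $V_{n-j}$ and on $V_j$, and
\begin{equation}\label{eq_cycle}
  x=g(y),\qquad \tau=\det(\lambda-BA).
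\end{equation}
Write $g=(g_1/g_0,\ldots,g_N/g_0)$, where the $g_i$ have degree at most $b$ and no common zero. Then $g_0(y)$ is a unit of $\O$. The entries of $g_0^2Dg$ are polynomials of degree at most $2b$. We use the same notation for $h$.

\subsection{The auxiliary polynomial}

\begin{lem}\label{lem_eliminate}
There is a nonzero polynomial $\Pi(y,t)$, of degree at most $3\Delta b$ in $y$ and at most $\Delta$ in $t$, whose image in $\O$ lies in $(\tau)$.
\end{lem}

\begin{proof}
Lemma \ref{lem_complexity}(3) gives relations
\begin{align*}
  p(x,y,t,\alpha)&=0,& e(x,y,t)A&=\tilde A(x,y,t,\alpha)&&\text{on }V_{n-j},\\
  q(x,y,s,\beta)&=0,& e'(x,y,s)B&=\tilde B(x,y,s,\beta)&&\text{on }V_j,
\end{align*}
of degree at most $D^C$. The ring $\C[x,y,t,s,\alpha,\beta]/(p,q)$ maps to $\O$, and it is free of finite rank over $\C[x,y,t,s]$. Let $\Pi_0(x,y,t,s)$ be the norm of its element $\det(\lambda ee'-\tilde B\tilde A)$. An element divides its norm, and this element maps to $(ee')^N\tau$. So $\Pi_0$ maps into $(\tau)$. Its degree is at most $D^C$, with $C$ independent of $j$, and we choose $C_2$ so that $\deg\Pi_0\le\Delta$.

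We claim that $\Pi_0\ne0$. Fix a general $(x,y)$. By (\ref{eq_fiber}), as $(A,B)$ runs through a component of $V_{n-j}(x,y)\times V_j(y,x)$, the matrix $\xi_x^{-1}BA\xi_x$ runs through a component of $\gamma^nG$. By Proposition \ref{prop_transverse}, the pairs with $\det(\lambda-BA)=0$ form a set of dimension less than $2r$. Hence none of them lies over a general $(t,s)\in\C^{2r}$. The value of $\Pi_0$ at a general point is the product of $(ee')^N\det(\lambda-BA)$ over the pairs above that point, which proves the claim.

Put $\Pi(y,t)=g_0(y)^{2\Delta}\,\Pi_0(g(y),y,t,s(y))$. This is a polynomial with the stated degrees. It is nonzero by Lemma \ref{lem_independent}(1), applied to a nonzero coefficient of $\Pi_0$ with respect to $t$. It maps into $(\tau)$ by (\ref{eq_cycle}).
\end{proof}

The degree of $\Pi$ in $y$ is too large to be useful. We now lower it by means of the relation $x=g(y)$. Put
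\begin{equation*}
  m=\left\lceil b^{\,1-1/(2N+2)}\right\rceil .
\end{equation*}
For $C_3$ large we have $m\ge2\Delta$ and $3m\le b$.

\begin{lem}\label{lem_auxiliary}
There is a nonzero polynomial $Q(x,y,t)$, of degree at most $m$ in each of the three groups of variables, whose image in $\O$ lies in $(\tau)$.
\end{lem}

\begin{proof}
Let $S(u,v)$ be the space of polynomials of degree at most $u$ in $y$ and at most $v$ in $t$. Its dimension is $\binom{u+N}{N}\binom{v+r}{r}$. Consider the linear map
\begin{equation*}
  Q\longmapsto g_0(y)^mQ(g(y),y,t)\ \in\ S(2bm,m)\big/\,\Pi\cdot S(2bm-3\Delta b,\,m-\Delta).
\end{equation*}
For $0\le w\le u$ we have $\binom{u-w+k}{k}\ge(1-kw/u)\binom{u+k}{k}$. So the target has dimension at most
\begin{equation*}
  \left(\frac{3N\Delta}{2m}+\frac{r\Delta}{m}\right)\dim S(2bm,m)
  \le\frac{3N^2\Delta}{m}\,(2b)^N\binom{m+N}{N}\binom{m+r}{r}.
\end{equation*}
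The source has dimension $\binom{m+N}{N}^2\binom{m+r}{r}$. The kernel is therefore nonzero if
\begin{equation*}
  m^{N+1}>3N^2\,2^N N!\,\Delta b^N.
\end{equation*}
This holds for $C_3$ large, because $m^{N+1}\ge b^{N+1/2}$, $b=D^{C_3}$ and $\Delta=D^{C_2}$. If $Q$ is in the kernel, then $g_0(y)^mQ(x,y,t)$ is a multiple of $\Pi$ in $\O$ by (\ref{eq_cycle}). As $g_0(y)$ is a unit, $Q$ maps into $(\tau)$.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem \ref{thm_eigenvalue}]
With $Q$ from Lemma \ref{lem_auxiliary}, put
\begin{equation*}
  R(x)=h_0(x)^{3m}\,Q(x,h(x),t(x)).
\end{equation*}
This is a polynomial of degree at most $4am$ whose image in $\O$ lies in $(\tau)$. It is nonzero by Lemma \ref{lem_independent}(2), since $\deg Q\le3m\le b$. Lemma \ref{lem_bezout} and $ab=d^n$ give
\begin{equation*}
  \dim_\C\O/(\tau)\le4am(d^n+1)^{N-1}\le2^{N+2}\,d^{Nn}\,b^{-1/(2N+2)}.
\end{equation*}
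By (\ref{eq_scale}) we have $b\ge d^{j_0}$, and $j_0\ge n/(4K^{N^2+1})$ for large $n_0$. Since $K$ depends only on $N$ and $d\ge2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_count}]
Take $\lambda=1$. Then $\tau$ is the Jacobian determinant of the equations $x-f^n(x)=0$. The Jacobian of a zero-dimensional complete intersection over $\C$ generates the socle of each of its local rings \cite{EL,SS}. So $\O/(\tau)$ has length $a_P(n)-1$ at $P$, and
\begin{equation*}
  \sum_{a_P(n)\ge2}a_P(n)\le2\dim_\C\O/(\tau).
\end{equation*}
Theorem \ref{thm_eigenvalue} bounds the right side. A point of $\Fix(f^n)$ whose minimal period is not $n$ has period at most $n/2$, and by (\ref{eq_total}) there are at most $\sum_{k\le n/2}2d^{Nk}\le4d^{Nn/2}$ such points. The total (\ref{eq_total}) differs from $d^{Nn}$ by at most $2d^{(N-1)n}$. Both assertions follow after decreasing $c$ and increasing $n_0$.
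\end{proof}

\section{Consequences, Examples, and Next Steps}\label{sect_examples}

\subsection{Consequences}

In the two corollaries, $c>0$ and $n_0$ again depend only on $N$. The first is a uniform and asymptotically sharp form of the Zariski density of periodic points.

\begin{cor}\label{cor_dense}
Let $\delta_n(f)$ be the least degree of a hypersurface containing all points of minimal period $n$. For $n\ge n_0$,
\begin{equation*}
  (1-d^{-cn})\,d^n\le\delta_n(f)\le d^n+1.
\end{equation*}
\end{cor}

\begin{proof}
The fixed point equations give the upper bound. By Lemma \ref{lem_bezout}, there are at most $\delta_n(f)(d^n+1)^{N-1}$ points of minimal period $n$. Compare with Theorem \ref{thm_count}.
\end{proof}

\begin{cor}
For all $n\ge n_0$ and $k\ge0$, there is a point whose orbit enters a cycle of length $n$ after exactly $k$ steps.
\end{cor}

\begin{proof}
The critical hypersurface has degree $(N+1)(d-1)$. By Corollary \ref{cor_dense}, for large $n_0$ it misses some point $P$ of minimal period $n$. This settles $k=0$. As $P$ is not critical, $f(P)$ has a second preimage $P'$. The point $P'$ is not periodic, because $f$ is injective on periodic points. For $k\ge1$, take any point of $f^{-(k-1)}(P')$.
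\end{proof}

\subsection{Examples}

\begin{exmp}
The polynomial map $(x_1+x_1^d,x_2^d,\ldots,x_N^d)$ extends to a morphism of $\P^N$. Its $n$-th iterate has $d^{(N-1)n}$ affine fixed points with $x_1=0$, each of multiplicity $d$. So no bound like (\ref{eq_fatou}) holds for $N\ge2$, and $c\le1$ in Theorem \ref{thm_count}.
\end{exmp}

\begin{exmp}
The map $(x-y^d,x^d)$ extends to a morphism of $\P^2$. Its only affine fixed point is the origin, which has multiplicity $d^2$. So some lower bound on $n$ is needed, however large $d$ is.
\end{exmp}

\begin{exmp}
In characteristic $p$ the map $f(x)=x+x^p$ satisfies $f^n(x)=x+x^{p^n}$ whenever $n$ is a power of $p$. So Theorem \ref{thm_count} fails in positive characteristic. Here there is an invariant structure with $G=\{1\}$ and $\gamma=1$, which Proposition \ref{prop_transverse} excludes over $\C$.
\end{exmp}

\subsection{Next steps}

Our value of $c$ is very small, and we have not determined the best exponent. Theorem \ref{thm_eigenvalue} treats one eigenvalue at a time, so it does not give a uniform bound for the total number of non-repelling points of period $n$. It also says nothing about periods below $n_0$. It would be interesting to know whether, as in Baker's theorem, only finitely many pairs $(n,d)$ admit a morphism of $\P^N$ with no point of minimal period $n$.

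\begin{thebibliography}{DDK25}

\bibitem[Bak64]{Baker}
I.~N. Baker, \emph{Fixpoints of polynomials and rational functions}, J. London Math. Soc. \textbf{39} (1964), 615--622.

\bibitem[BD99]{BD}
Jean-Yves Briend and Julien Duval, \emph{Exposants de {L}iapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbf{CP}^k$}, Acta Math. \textbf{182} (1999), 143--157.

\bibitem[Cas06]{Casale}
Guy Casale, \emph{Enveloppe galoisienne d'une application rationnelle de $\P^1$}, Publ. Mat. \textbf{50} (2006), 191--202.

\bibitem[CZ13]{CZ}
Pietro Corvaja and Umberto Zannier, \emph{Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields}, J. Eur. Math. Soc. \textbf{15} (2013), 1927--1942.

\bibitem[DDK25]{DDK}
Henry De~Th\'elin, Tien-Cuong Dinh, and Lucas Kaufmann, \emph{Exponential equidistribution of periodic points for endomorphisms of $\P^k$}, preprint, 2025.

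\bibitem[EL77]{EL}
David Eisenbud and Harold~I. Levine, \emph{An algebraic formula for the degree of a $C^\infty$ map germ}, Ann. of Math. \textbf{106} (1977), 19--44.

\bibitem[FS94]{FS}
John~Erik Forn{\ae}ss and Nessim Sibony, \emph{Complex dynamics in higher dimension {I}}, Ast\'erisque \textbf{222} (1994), 201--231.

\bibitem[Hei83]{Heintz}
Joos Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem[Hut10]{Hutz}
Benjamin Hutz, \emph{Dynatomic cycles for morphisms of projective varieties}, New York J. Math. \textbf{16} (2010), 125--159.

\bibitem[Mil06]{Milnor}
John Milnor, \emph{Dynamics in one complex variable}, third ed., Princeton University Press, 2006.

\bibitem[Osg85]{Osgood}
Charles~F. Osgood, \emph{Sometimes effective {T}hue--{S}iegel--{R}oth--{S}chmidt--{N}evanlinna bounds, or better}, J. Number Theory \textbf{21} (1985), 347--389.

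\bibitem[Phi86]{Philippon}
Patrice Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem[SS75]{SS}
G\"unter Scheja and Uwe Storch, \emph{\"Uber {S}purfunktionen bei vollst\"andigen {D}urchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

\end{thebibliography}

\end{document}
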